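\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zn}{\Z/n\Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\tO}{\widetilde O}
\newcommand{\sm}{\smallsetminus}

\title[The polynomial van der Waerden theorem in random subsets]
{The Location of the Threshold for the Polynomial van der Waerden Theorem in Random Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the threshold for the polynomial van der Waerden theorem in random subsets of $\Zn$ for prime $n$. For $k\ge3$ and $r\ge2$, the property that every $r$-colouring yields a monochromatic progression $x,x+y,\dots,x+y^{k-1}$ has a sharp threshold at $(\alpha_{k,r}/n)^{1/(k-1)}$, where $\alpha_{k,r}$ is the $r$-colourability threshold of the random $k$-uniform hypergraph. The same constant governs all almost linear quasirandom patterns. For ordinary arithmetic progressions we show that just above the threshold every colouring has linearly many monochromatic progressions, with exponentially small failure probability.

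The proof combines an interpolation between the arithmetic and the random hypergraph with an iterative repair of almost proper colourings.
\end{abstract}

\maketitle

\section{Introduction}

Many theorems of Ramsey theory remain true inside sparse random sets, and in most classical cases the order of magnitude of the required density is known. For a finite set $V$ let $V_p$ contain each element independently with probability $p$. We write $A\to(k\text{-AP})_r$ if every $r$-colouring of $A$ has a monochromatic arithmetic progression with $k$ elements. R\"odl and Ruci\'nski~\cite{RR95,RR97} proved that the threshold for this property in $[n]_p$ is of order $n^{-1/(k-1)}$. In $\Zn$ the threshold is known to be sharp. This is due to Friedgut, H\`an, Person and Schacht~\cite{FHPS} for two colours and to Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS} in general.

\begin{theorem}[\cite{FHPS,FKSS}]\label{thm:old}
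For $k\ge3$ and $r\ge2$ there is a function $c(n)=\Theta(1)$ such that for every $\eps>0$
\[
\lim_{n\to\infty}\PP\big((\Zn)_p\to(k\text{-AP})_r\big)=
\begin{cases}
0,&\text{if }p\le(1-\eps)c(n)n^{-\frac1{k-1}},\\
1,&\text{if }p\ge(1+\eps)c(n)n^{-\frac1{k-1}}.
\end{cases}
\]
\end{theorem}

Both proofs argue by contradiction from Friedgut's criterion~\cite{Fri}. They do not tell us what $c(n)$ is, or even whether it converges. The question of convergence is raised for graphs in~\cite{FKSS} and by Conlon~\cite[Problem~2.4]{Con}, and we know of no arithmetic Ramsey property for which the literature answers it. We answer it for the polynomial van der Waerden theorem of Bergelson and Leibman~\cite{BL} in prime fields, and we identify the limit.

The limit comes from the binomial random $k$-uniform hypergraph $\mathbb H(N,\alpha)$ with $N$ vertices and $\alpha N$ expected edges. There is a constant $\alpha_{k,r}$ such that $\mathbb H(N,\alpha)$ is asymptotically almost surely (a.a.s.) $r$-colourable for $\alpha<\alpha_{k,r}$ and a.a.s.\ not $r$-colourable for $\alpha>\alpha_{k,r}$. For $r=2$ this was proved by Zakharov~\cite{Zak}, following the solution of the satisfiability conjecture~\cite{Car,OAI}, and one has $\alpha_{k,2}=2^{k-1}\ln2-O(1)$ (see~\cite{CZ}). We do not rely on these results, and the existence of $\alpha_{k,r}$ for all $r$ will come out of the proof.

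Let $P=(P_1,\dots,P_{k-1})$ be linearly independent integer polynomials without constant terms, with $P_1(y)=y$. A \emph{$P$-progression} is a $k$-element set of the form $\{x,x+P_1(y),\dots,x+P_{k-1}(y)\}$. We write $A\to(P)_r$ if every $r$-colouring of $A$ has a monochromatic one. For prime $n$ there are $n^2/a(P)+O(n)$ such sets in $\Zn$, where the integer $a(P)$ counts the symmetries of $P$. For $P=(y,y^2,\dots,y^{k-1})$ we have $a(P)=1$. The following is our main result.

\begin{theorem}\label{thm:main}
Let $k\ge3$, $r\ge2$, let $P$ be as above and put $c=(a(P)\alpha_{k,r})^{1/(k-1)}$. For every $\eps>0$, as $n$ tends to infinity through the primes,
\[
\lim\PP\big((\Zn)_p\to(P)_r\big)=
\begin{cases}
0,&\text{if }p\le(1-\eps)c\,n^{-\frac1{k-1}},\\
1,&\text{if }p\ge(1+\eps)c\,n^{-\frac1{k-1}}.
\end{cases}
\]
\end{theorem}

For ordinary arithmetic progressions we do not prove that $c(n)$ converges. However, one half of the argument applies to them and strengthens Theorem~\ref{thm:old}: as soon as one monochromatic progression is unavoidable, so are linearly many.

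\begin{theorem}\label{thm:linear}
Let $k\ge3$, $r\ge2$ and let $V$ be $[n]$ or $\Zn$. There is $\hat p=\Theta(n^{-1/(k-1)})$ such that for every $\eps>0$ there is $\delta>0$ with the following properties. A.a.s.\ $V_{(1-\eps)\hat p}\not\to(k\text{-AP})_r$. For large $n$, with probability at least $1-e^{-\delta\hat pn}$, every $r$-colouring of $V_{(1+\eps)\hat p}$ has at least $\delta\hat pn$ monochromatic $k$-APs.
\end{theorem}

Both results are instances of statements about a sequence of $k$-uniform hypergraphs $H$ on vertex sets $V$ of size $n$. Throughout, $k\ge3$ and $r\ge2$ are fixed, and $\Delta_1$ and $\Delta_2$ denote maximum degree and maximum codegree. We call $H$
\begin{itemize}
\item \emph{almost linear} if $e(H)=\Omega(n^2)$, $\Delta_1(H)=O(n)$, $\Delta_2(H)\le\log n$, and the matrix of codegrees is within $\sqrt n\log n$ in operator norm of a matrix with entries $O(1)$;
\item \emph{supersaturated} if for every $z>0$ there is $\xi>0$ such that, for large $n$, every set of $zn$ vertices spans at least $\xi n^2$ edges;
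\item \emph{quasirandom} if $e(H[W])=(|W|/n)^ke(H)+o(n^2)$ uniformly for $W\subseteq V$.
\end{itemize}
Note that $H$ is almost linear whenever $e(H)=\Omega(n^2)$ and $\Delta_2(H)=O(1)$. For $Y\subseteq V$ let $\tau(Y)$ be the least number of vertices whose removal makes $H[Y]$ $r$-colourable.

\begin{theorem}\label{thm:repair}
Let $H$ be almost linear and supersaturated, $p=\Theta(n^{-1/(k-1)})$ and $\eps>0$. If $\EE\tau(V_{(1+\eps)p})=o(pn)$, then $H[V_p]$ is a.a.s.\ $r$-colourable.
\end{theorem}

\begin{theorem}\label{thm:universal}
There is a constant $0<\alpha_{k,r}<\infty$ such that the following holds for every almost linear quasirandom $H$ and every $p$ with $p^{k-1}e(H)/n\to\alpha\in(0,\infty)$. If $\alpha<\alpha_{k,r}$, then $H[V_p]$ is a.a.s.\ $r$-colourable. If $\alpha>\alpha_{k,r}$, then it is a.a.s.\ not $r$-colourable. The same is true for $\mathbb H(N,\alpha)$.
\end{theorem}

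Theorem~\ref{thm:universal} also locates the threshold for Schur's theorem in quasirandom groups. In non-abelian finite simple groups of order $n$, for example, monochromatic triples $\{x,y,xy\}$ become unavoidable at $p=\sqrt{\alpha_{3,r}/n}$.

One of our tools is the interpolation method of Guerra and Toninelli~\cite{GT}, in its form for sparse models~\cite{FL,BGT}. For Theorem~\ref{thm:repair} we need neither Friedgut's criterion nor containers. We do take from~\cite{FHPS} the idea that a second round of exposure destroys every colouring which forces the colour of many further vertices, and from~\cite{RR97} the analysis of small obstructions by longest paths. Comparing the effect of one vertex with that of a few random constraints goes back to~\cite{Fri} and is central in~\cite{Car,OAI}. We also mention two related lines of work. The probability that $V_p$ spans no edge at all was determined in the same range of $p$ in~\cite{JPPS,KP}, and Mitzenmacher~\cite{Mit} conjectured a similar universality for a different model, in which the progressions are sampled instead of the points.

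\section{Universality of approximate thresholds}\label{sec:approx}

From now on $p=\Theta(n^{-1/(k-1)})$ and $m=pn$. Thus
\[
np^{k-1}=\Theta(1),\qquad n^2p^k=\Theta(m)\qquad\text{and}\qquad p=\Theta(m^{-1/(k-2)}).
\]
For a hypergraph $G$ let $\mu(G)$ be the least number of monochromatic edges in an $r$-colouring. In this section we show that, up to $o(m)$, the expectation of $\mu(H[V_p])$ depends only on the numbers $e(H[W])$.

A \emph{weighting} is a function $\pi\colon\binom Vk\to[0,1]$ for which the $k$-sets containing a given vertex have total weight $O(n)$ and those containing a given pair have total weight $O(\log n)$. Let $G_\pi$ contain every $k$-set $e$ independently with probability $\pi(e)$.

\begin{lemma}\label{lem:compare}
Let $\pi$ and $\pi'$ be weightings with $\sum_{e\subseteq W}(\pi'(e)-\pi(e))=o(n^2)$ uniformly for $W\subseteq V$. Then $\EE\mu(G_{\pi'}[V_p])-\EE\mu(G_\pi[V_p])=o(m)$.
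\end{lemma}

\begin{proof}
Fix $0<\theta<1$. Give an $r$-colouring of $G$ with $j$ monochromatic edges the weight $(1-\theta)^j$ and let $Z(G)$ be the sum of all weights. Then
\begin{equation}\label{eq:Z}
0\le\log Z(G)-\mu(G)\log(1-\theta)\le v(G)\log r.
\end{equation}
Let $X=V_p$, $G=G_{(1-t)\pi+t\pi'}$ and $F(t)=\EE\log Z(G[X])$. Since $\theta$ may be taken arbitrarily close to $1$, it suffices to show that $F'(t)=o(m)$ uniformly in $t\in[0,1]$. We have
\begin{equation}\label{eq:deriv}
F'(t)=p^k\sum_e\big(\pi'(e)-\pi(e)\big)\,\EE\log\frac{Z(G[X\cup e]+e)}{Z(G[X\cup e]-e)}.
\end{equation}
The logarithm is bounded, and $p^k\sum_e(\pi(e)+\pi'(e))=O(m)$.

Let $\langle\cdot\rangle$ denote the average over colourings $\sigma$ of $G[X]$, taken in proportion to their weights. For $x\notin X$ let $d(x)$ be the degree of $x$ in $G[X\cup\{x\}]$. For $i\in[r]$ let $h_x(\sigma,i)=(1-\theta)^j$, where $j$ is the number of these edges whose other vertices all have colour $i$. For $x\in X$ put $d(x)=0$ and $h_x=1$. Define
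\[
M_e=\Big\langle\prod_{x\in e}\frac1r\sum_{i}h_x(\sigma,i)\Big\rangle
\qquad\text{and}\qquad
N_e=r^{-k}\sum_i\Big\langle\prod_{x\in e}h_x(\sigma,i)\Big\rangle .
\]
With probability $1-O(p\log n)$ the set $e$ is disjoint from $X$ and no other edge of $G[X\cup e]$ has two vertices in $e$. In that case the logarithm in~\eqref{eq:deriv} equals $\log(1-\theta N_e/M_e)$. As $0\le N_e\le M_e\le1$, this substitution changes $F'(t)$ by $o(m)$. Since $\EE d(x)=O(1)$, inserting the factor $\prod_{x\in e}\mathbf 1[d(x)\le D]$ changes it by $O(m/D)$.

When this factor is $1$ we have $M_e\ge(1-\theta)^{kD}$. On this compact range we approximate $\log(1-\theta N_e/M_e)$ within $1/D$ by a fixed polynomial in $N_e$ and $M_e$. Now expand a monomial $N_e^aM_e^b\prod_{x\in e}\mathbf 1[d(x)\le D]$ by using $a+b$ independent copies of $\sigma$. Up to a constant factor it becomes an average of products $\prod_{x\in e}f(x)$, over a distribution of functions $f\colon V\to[0,1]$ that does not depend on $e$. For every such $f$,
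\[
\sum_e\big(\pi'(e)-\pi(e)\big)\prod_{x\in e}f(x)=o(n^2),
\]
as we see by applying the assumption to the random set that contains each $x$ with probability $f(x)$. Hence $F'(t)=O(m/D)+o(m)$ for every $D$.
\end{proof}

The next lemma is the standard argument from~\cite{BGT}, which we include for completeness. Let $G_N(\alpha)$ have $N$ vertices and a Poisson number of edges with mean $\alpha N$, each of them a uniformly random $k$-tuple of vertices.

\begin{lemma}\label{lem:limit}
The limit $\mu_\infty(\alpha)=\lim_N\EE\mu(G_N(\alpha))/N$ exists and is non-decreasing in $\alpha$. The number $\alpha_{k,r}=\sup\{\alpha\colon\mu_\infty(\alpha)=0\}$ is positive and finite.
\end{lemma}

\begin{proof}
Split the vertices into two blocks of sizes $N_1$ and $N_2$. Take Poisson numbers of unrestricted edges, with mean $t\alpha N$, and of edges inside block $i$, with mean $(1-t)\alpha N_i$. For $\ell$ independent colourings from $\langle\cdot\rangle$ and $u\in[r]^\ell$, let $R_u$ be the proportion of vertices with colour sequence $u$, and let $R_{u,i}$ be this proportion in block $i$. Expanding the logarithm gives
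\[
\frac{d}{dt}\EE\log Z=\alpha N\sum_{\ell\ge1}\frac{\theta^\ell}{\ell}\sum_{u\in[r]^\ell}
\EE\Big\langle\frac{N_1}NR_{u,1}^k+\frac{N_2}NR_{u,2}^k-R_u^k\Big\rangle\ge0
\]
by convexity. So $\EE\log Z(G_N(\alpha))$ is superadditive, and the limit exists by Fekete's lemma and~\eqref{eq:Z}. Monotonicity is clear. For $\alpha<1/(k(k-1))$ all but $o(N)$ edges, in expectation, lie in components that are trees, whence $\mu_\infty(\alpha)=0$. A fixed colouring makes a random edge monochromatic with probability at least $r^{1-k}$, so Chernoff's bound and a union bound give $\mu_\infty(\alpha)>0$ for large $\alpha$.
\end{proof}

We take this as the definition of $\alpha_{k,r}$. The two lemmas combine as follows.

\begin{cor}\label{cor:approx}
Let $H$, $p$ and $\alpha$ be as in Theorem~\ref{thm:universal}. Then $\EE\tau(V_p)=o(m)$ if $\alpha<\alpha_{k,r}$, and $\EE\tau(V_p)=\Omega(m)$ if $\alpha>\alpha_{k,r}$.
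\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:compare} to the indicator function of $H$ and the constant weighting $\pi'=e(H)/\binom nk$. Given $|V_p|=N=(1+o(1))m$, the hypergraph $G_{\pi'}[V_p]$ can be coupled with $G_N(\alpha)$ so that they differ in $o(N)$ edges in expectation. Therefore $\EE\mu(H[V_p])=(\mu_\infty(\alpha)+o(1))m$. For every $D$,
\[
\tau(V_p)\le\mu(H[V_p])\le D\tau(V_p)+\frac1D\sum_{x\in V_p}\deg(x)^2,
\]
and the last sum has expectation $O(n^2p^k+n^3p^{2k-1}+n^2p^{k+1}\log n)=O(m)$.
\end{proof}

\section{Lemmas and the proofs of the main theorems}

Corollary~\ref{cor:approx} provides colourings with $o(m)$ monochromatic edges. In this section we state the lemmas that remove these edges and deduce our theorems.

\subsection{Outline of the proof}
Suppose we have a colourable set $Y\subseteq V_p$ that misses only a few vertices, which we call \emph{holes}. A hole $x$ can be given colour $1$ if each of its edges contains another vertex that avoids colour $1$. To show that such demands can be met, we put \emph{marks} on a small proportion of the vertices, each forbidding one colour, and we keep track of the probability that $Y$ can be coloured in the presence of fresh random marks. If this probability is $e^{-\delta m}$, then roughly speaking only a proportion $\delta$ of the vertices is reluctant to accept a mark. Since $k\ge3$, every edge at $x$ offers at least two vertices to choose from. Hence only a proportion of about $\delta^2$ of all $x\in V$ cannot be added to $Y$ (Lemma~\ref{lem:expensive}). After filling holes greedily, a first moment argument shows that far fewer holes remain.

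Every such round uses up some of the marks. The others are treated as part of the instance and are repaired together with it, so that they can serve in later rounds. The slack in $p$ and supersaturation start the process (Lemma~\ref{lem:start}), and after $O(\log\log n)$ rounds no hole is left.

\subsection{Lemmas}
Let $H$, $p$ and $\eps$ be as in Theorem~\ref{thm:repair}. Fix $b_0=o(m)$ such that a.a.s.\ $\tau(V_{(1+\eps)p})\le b_0$, and put
\[
\eta=\frac1{200k},\qquad q=\frac{10}\eta\qquad\text{and}\qquad d_0=\frac{2\log n}{\log\log n}.
\]
We always assume that $n$ is large. Two elements of a set $Y\subseteq V$ are \emph{adjacent} in $Y$ if they lie in a common edge of $H[Y]$.

Every element $v$ of the sets considered below carries a \emph{label} $(t(v),i(v))\in(0,1]\times\{1,2\}$. We let $X$ be $V_p$ with independent uniform labels. An element is \emph{$s$-marked} if $t(v)\le s$. A set $Y$ is \emph{$s$-feasible} if for every set $I$ of pairwise non-adjacent $s$-marked elements of $Y$ there is a proper $r$-colouring $\sigma$ of $H[Y]$ with $\sigma(v)\ne i(v)$ for all $v\in I$. Removing marks preserves feasibility, and $0$-feasible means $r$-colourable.

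Let $\cD(s,\beta,\delta)$ be the event that $X$ can be made $s$-feasible by deleting at most $\delta\beta m$ elements with $t\le\beta$ and at most $b_0$ elements with $t>\beta$.

\begin{lemma}\label{lem:start}
For all $\delta,\zeta>0$ and every sufficiently small constant $s>0$, the event $\cD(s,s,\delta)$ has probability at least $1-\zeta$.
\end{lemma}

The proof is given in Section~\ref{sec:start}. Next we set up a round, which passes from a level $s\le1/2$ to a level $0\le s'<s$. Let $Y^*$ arise from $Y$ by giving a fresh uniform label from $(s',1]\times\{1,2\}$ to every element that is not $s'$-marked. Such an element \emph{receives the mark $i$} if its new label lies in $(s',s]\times\{i\}$. This has probability
\[
\rho=\frac{s-s'}{2(1-s')}\le\frac14.
\]
We put
\[
g(Y)=\PP(Y^*\text{ is $s$-feasible})\qquad\text{and}\qquad L(Y)=-\log g(Y).
\]
If $g(Y)>0$, then $Y$ is $s'$-feasible.

An element of $Y$ is \emph{blocked} if it is $s'$-marked or adjacent in $Y$ to an $s'$-marked element. The \emph{star} of $x\in V\sm Y$ consists of the edges of $H[Y\cup\{x\}]$ through $x$. It is \emph{clean} if these edges pairwise meet only in $x$ and no edge of $H[Y]$ contains two vertices of the star. A \emph{transversal} of a clean star consists of one unblocked element of $Y$ from each of its edges. We call $x$ \emph{expensive} if its star is clean and there is $i\in\{1,2\}$ such that every transversal $A$ satisfies
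\begin{equation}\label{eq:expensive}
\PP(Y^*\text{ is $s$-feasible}\mid\text{all of $A$ receives the mark $i$})<g(Y)/4.
\end{equation}

\begin{observation}\label{obs:insert}
Suppose that $x$ has a clean star, is not expensive, and that at most $D$ vertices lie within distance two of $x$ in $Y\cup\{x\}$. Then $g(Y\cup\{x\})\ge2^{-D-2}g(Y)$, whatever the label of $x$.
\end{observation}

\begin{proof}
Let $i=3-i(x)$ and let $A$ be a transversal violating~\eqref{eq:expensive}. Let $U$ consist of $A$ and its neighbours in $Y$. No element of $U$ is $s'$-marked. With probability at least $g(Y)/4$ the fresh labels on $Y\sm U$ are such that $Y$ becomes $s$-feasible when $A$ receives the mark $i$ and $U\sm A$ stays unmarked. Independently, with probability at least $2^{-D}$, no element of $U\cup\{x\}$ receives a mark. Suppose that both events occur, and let $I$ be a set of pairwise non-adjacent marked elements of $(Y\cup\{x\})^*$. The elements of $(I\sm\{x\})\cup A$ are pairwise non-adjacent in $Y$. So $H[Y]$ has a proper colouring that respects the marks on $I\sm\{x\}$ and avoids colour $i$ on $A$. We give $x$ colour $i$.
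\end{proof}

We call $Y$ \emph{tame} if the following two conditions hold, where $C_0\ge1$ is a sufficiently large constant.
\begin{enumerate}
\item[(T1)] For all $w>0$ and $W\subseteq Y$ with $|W|\le wm$, at most $C_0(w^2+wp^{1/3})n$ vertices $x\in V$ lie in an edge $e$ with $e\sm\{x\}\subseteq W$.
\item[(T2)] Any two elements of $Y$ lie together in at most $\log^4n$ clean stars.
\end{enumerate}

\begin{lemma}\label{lem:expensive}
Let $Y$ be tame, $D\ge1$ and $\rho\ge(\log\log n)^{-3}$. Let $K$ be a set of expensive vertices whose stars have at most $\min\{D,d_0\}$ edges each and contain at most $w_0m$ blocked elements altogether. Then
\[
|K|=O(w^2+wp^{1/3})\,n,\qquad\text{where}\qquad w=w_0+\frac{D^3(1+L(Y))}{\rho m}.
\]
\end{lemma}

Vertices close to marks or on short cycles need separate care. A \emph{knot} is either a pair of edges with at least two common vertices, or three edges that pairwise meet in single, distinct vertices. If $x\in X$ lies in no knot of $H[X]$, then its star is clean with respect to every $Y\subseteq X\sm\{x\}$. Let $N_\ell(\cdot)$ denote the ball of radius $\ell$ in $X$ around a vertex or a set. A vertex of $X$ is \emph{bad} if it lies in a knot or within distance two of an $s'$-marked vertex, and \emph{good} otherwise. The \emph{clusters} are the components of the adjacency graph of $X$ restricted to the bad vertices, and $\Gamma_v$ is the cluster of $v$.

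\begin{lemma}\label{lem:typical}
For every $\zeta>0$ there is $C$ such that for every sufficiently small constant $s_0>0$ the following event $\cG$ has probability at least $1-\zeta$.
\begin{enumerate}
\item Every subset of $X$ is tame.
\item At most $mp\log^2n$ vertices lie in knots, and all other vertices of $X$ have degree at most $d_0$.
\item For $\beta\in\{s_0,1\}$ we have $\sum_{v\colon t(v)\le\beta}|N_2(v)|^q\le C\beta m$.
\item For every $s'\le s_0$ we have $\sum_{v\text{ bad}}|N_2(\Gamma_v)|^q\le Cm$.
\item For every $s'\le s_0$ the clusters that are not $s'$-feasible have at most $m^{\eta/2}$ vertices in total. For $s'=0$ there are no such clusters.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:typical} is proved in Section~\ref{sec:typical}. The last lemma describes the outcome of a round.

\begin{lemma}\label{lem:round}
For every $\zeta>0$ there is $\delta_0>0$ such that the following holds for every sufficiently small constant $s_0$, all $0\le s'<s\le s_0$ and all $0<\delta\le\delta_0$.
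\begin{enumerate}
\item[(a)] Let $s$, $s'$ and $\delta$ be constants with $\rho\ge\delta^{1/10}s_0$. Outside an event of probability $o(1)$, the events $\cG$ and $\cD(s,s_0,\delta)$ imply $\cD(s',s_0,\max\{\delta^{4/3},s_0^{1.9}\})$.
\item[(b)] Let $\delta\ge m^{\eta-1}$ and $\rho\ge\max\{\delta^{2/5},(\log\log n)^{-3}\}$. Outside an event of probability $2/m$, the events $\cG$ and $\cD(s,1,\delta)$ imply $\cD(s',1,\max\{\delta^{1+1/(5k)},m^{\eta-1}\})$.
\item[(c)] If in \textup{(b)} we have $s'=0$ and $\delta=m^{\eta-1}$, then outside an event of probability $o(1)$ they imply that $H[X]$ is $r$-colourable.
\end{enumerate}
\end{lemma}

We prove Lemmas~\ref{lem:expensive} and~\ref{lem:round} in Section~\ref{sec:round}.

\subsection{Proofs of the main theorems}
We shall use two concentration inequalities. If $f(V_p)$ changes by at most $1$ when one element is added, then (see~\cite{McD})
\begin{equation}\label{eq:conc}
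\PP(|f-\EE f|\ge u)\le2\exp\Big(-\frac{u^2}{2pn+2u/3}\Big).
\end{equation}
This applies to $\tau$ and to the matching number. The matrix Bernstein inequality~\cite[Theorem~1.6]{Tro} concerns independent centred matrices $Z_v$ of size at most $n\times n$. If $\|Z_v\|\le R$, and both $\sum\EE Z_vZ_v^{T}$ and $\sum\EE Z_v^TZ_v$ have norm at most $S^2$, then a.a.s.
\begin{equation}\label{eq:bernstein}
\Big\|\sum_vZ_v\Big\|=O\big(S\sqrt{\log n}+R\log n\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Given $\zeta>0$, choose $\delta_1\le\delta_0$ such that $\delta_1^{(4/3)^{j-1}/10}\le1/(16j^2)$ for all $j\ge1$, and then choose $s_0$ sufficiently small. By Lemmas~\ref{lem:start} and~\ref{lem:typical}, with probability at least $1-2\zeta$ both $\cG$ and $\cD(s_0,s_0,\delta_1)$ hold.

We apply Lemma~\ref{lem:round}(a) repeatedly. In the $j$-th application we lower the level by $s_0/(8j^2)$, so that $\rho\ge s_0/(16j^2)$. After a bounded number of rounds we obtain $\cD(s,s_0,s_0^{1.9})$ for some $s>3s_0/4$. This event implies $\cD(s,1,s_0^{2.8})$.

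We continue with part (b), lowering the level by $s_0/(8j^2)$ in its $j$-th application. There $\delta=s_0^{2.8(1+1/(5k))^{j-1}}$, and $\delta^{2/5}\le s_0/(16j^2)\le\rho$ because $s_0$ is small. After $O(\log\log n)$ rounds we reach $\delta=m^{\eta-1}$ at a level $s>s_0/2$. In particular $\rho\ge(\log\log n)^{-3}$ throughout, and the failure probabilities add up to $o(1)$. Now part (c) shows that $H[X]$ is $r$-colourable with probability at least $1-2\zeta-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
An almost linear quasirandom hypergraph is supersaturated. If $\alpha<\alpha_{k,r}$, we apply Corollary~\ref{cor:approx} to $(1+\eps)p$ for a small $\eps$, and then Theorem~\ref{thm:repair}. If $\alpha>\alpha_{k,r}$, we use Corollary~\ref{cor:approx} and~\eqref{eq:conc}.

For the last assertion let $n=\lceil N^{(k-1)/(k-2)}\rceil$, and let $H$ be the random hypergraph on $n$ vertices with edge probability $\alpha N/\binom Nk$. By Chernoff's bound, a.a.s.\ $H$ is quasirandom and satisfies $e(H)=(\alpha+o(1))n^2$, $\Delta_1=O(n)$ and $\Delta_2\le\log n$. By~\eqref{eq:bernstein} its codegree matrix is a.a.s.\ within $O(\sqrt{n\log n})$ of its expectation. So $H$ is a.a.s.\ almost linear. For $p=(1\pm\eps)N/n$ we have $p^{k-1}e(H)/n\to(1\pm\eps)^{k-1}\alpha$. Moreover, $H[V_p]$ is a binomial random hypergraph with the same edge probability as $\mathbb H(N,\alpha)$, and a.a.s.\ it has more, respectively fewer, than $N$ vertices. The claim follows by monotonicity.
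\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the hypergraph of $P$-progressions and put $P_0=0$. The polynomials $P_i-P_j$ with $i\neq j$ are not constant, so $\Delta_2(H)=O(1)$.

Two pairs $(x,y)$ and $(x',y')$ give the same edge if and only if for some permutation $\pi$ we have $x+P_i(y)=x'+P_{\pi(i)}(y')$ for all $0\le i<k$. The equations for $i=0,1$ determine $x$ and $y=P_{\pi(1)}(y')-P_{\pi(0)}(y')$. The others become polynomial equations in $y'$ with integer coefficients. These either hold identically or have $O(1)$ solutions modulo a large prime. Let $a(P)$ be the number of $\pi$ for which they hold identically. Then all but $O(n)$ pairs $(x,y)$ give an edge with exactly $a(P)$ representations. For $P_i(y)=y^i$, comparing degrees for $i=k-1$ forces $y=\pm y'$, and the equation for $i=2$ excludes $y=-y'$, so that $a(P)=1$.

Peluse~\cite[Theorem~1.1]{Pel}, extending work of Bourgain and Chang~\cite{BC}, proved that for linearly independent integer polynomials without constant terms there is $\gamma>0$ such that, for every large prime $n$ and every $W\subseteq\Zn$,
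\[
\big|\{(x,y)\colon x,x+P_1(y),\dots,x+P_{k-1}(y)\in W\}\big|=\frac{|W|^k}{n^{k-2}}+O(n^{2-\gamma}).
\]
Hence $H$ is almost linear and quasirandom with $e(H)=n^2/a(P)+O(n)$. The result follows from Theorem~\ref{thm:universal} and monotonicity.
\end{proof}

The statement on groups is obtained in the same way. Suppose that all non-trivial irreducible representations of a group of order $n$ have dimension at least $d\to\infty$. Then every set $W$ contains $|W|^3/n+o(n^2)$ triples $(x,y,xy)$, by a result of Gowers~\cite{Gow}. A triple is degenerate or has a second representation only if $x=y$, $xy=yx$, $x^2=1$, $y^2=1$, $xyx=y$ or $yxy=x$. As there are at most $1+n/d^2$ conjugacy classes, this concerns $o(n^2)$ pairs. So the triples form a quasirandom hypergraph with $(1+o(1))n^2$ edges and codegrees at most $6$.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The hypergraph of $k$-APs has bounded codegrees, and it is supersaturated by Szemer\'edi's theorem and the averaging argument of Varnavides~\cite{Var}. Define $\hat p$ by $\PP(\tau(V_{\hat p})=0)=1/2$. By~\cite{RR95,RR97} and Theorem~\ref{thm:old} we have $\hat p=\Theta(n^{-1/(k-1)})$. From~\eqref{eq:conc} we get $\EE\tau(V_{\hat p})=o(\hat pn)$, and Theorem~\ref{thm:repair} gives the first assertion.

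If $\EE\tau(V_{(1+\eps)\hat p})=o(\hat pn)$ along a subsequence, then Theorem~\ref{thm:repair} contradicts the definition of $\hat p$. So this expectation is $\Omega(\hat pn)$. The second assertion follows from~\eqref{eq:conc}, since every colouring has at least $\tau$ monochromatic edges.
\end{proof}

\section{Proof of Lemma~\ref{lem:start}}\label{sec:start}

Let $X'$ consist of the elements of $X$ that are not $s$-marked, and let $R$ be an independent copy of $V_{\eps p}$. A.a.s.\ $X'$ satisfies $|X'|\le2m$ and $\PP_R(\tau(X'\cup R)\le b_0)\ge1/2$. We fix such an $X'$.

For $Y\subseteq X'$ and a set $S$ of proper colourings of $H[Y]$, we say that $R$ is \emph{successful} if some $\sigma\in S$ extends to a proper colouring of $Y$ together with all but $b_0$ elements of $R\sm X'$. Let $h(S)$ be the probability of success. By the pigeonhole principle we can fix $Y$ with $|X'\sm Y|\le b_0$ such that the set $S_0$ of all proper colourings of $H[Y]$ has $h(S_0)\ge e^{-o(m)}$. For $x\notin X'$ let $S_{x,i}$ be the set of those $\sigma\in S$ that extend properly to $Y\cup\{x\}$ with a colour other than $i$ on $x$.

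\begin{fact}\label{fact:cheap}
For every $z>0$ there are $\gamma,\lambda>0$, independent of $s$, such that whenever $h(S)\ge e^{-\gamma m}$ and $i\in\{1,2\}$, all but $zn$ vertices $x\notin X'$ satisfy $h(S_{x,i})\ge\lambda h(S)$.
\end{fact}

\begin{proof}
Suppose that the set $W$ of exceptions has more than $zn$ elements, and put $F(\sigma)=\{x\in W\colon\sigma\in S_{x,i}\}$. For every successful $R$ choose a colouring $\sigma_R$ that witnesses the success. For $x\in W$ the probability that $R$ is successful and $x\in F(\sigma_R)$ is less than $\lambda h(S)$. By Markov's inequality, with probability at least $h(S)/2$ the set $R$ is successful and $|F(\sigma_R)|\le2\lambda n$.

By supersaturation $W$ spans $\xi n^2$ edges. For $\eps'\le\eps$ the set $W_{\eps'p}$ spans in expectation $\Omega(\xi\eps'^km)$ edges and $O(\eps'^{2k-1}m)+o(m)$ pairs of intersecting edges. Taking $\eps'$ small we see that the expected matching number of $H[R\cap W]$ is $\Omega(m)$. By~\eqref{eq:conc} there is $\gamma_1=\gamma_1(z)>0$ such that $R\cap W$ contains $2\gamma_1m$ disjoint edges with probability at least $1-e^{-\gamma_1m}$. If $R$ is also successful, then all but $b_0$ of these edges contain a vertex coloured differently from $i$. Such a vertex lies in $F(\sigma_R)$, and hence $|R\cap F(\sigma_R)|\ge\gamma_1m$.

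The probability that $|R\cap F(\sigma)|\ge\gamma_1m$ for some $\sigma$ with $|F(\sigma)|\le2\lambda n$ is at most
\[
r^{2m}\Big(\frac{2e\lambda\eps}{\gamma_1}\Big)^{\gamma_1m}\le e^{-\gamma_1m}
\]
for small $\lambda$. Thus $h(S)\le4e^{-\gamma_1m}$, which is a contradiction for $\gamma=\gamma_1/2$.
\end{proof}

Let $z=\delta/6$ and let $s$ be so small that $\lambda^{2s}>e^{-\gamma/2}$. Given $X'$, the set $X\sm X'$ is a binomial subset of $V\sm X'$, and a.a.s.\ it has at most $2sm$ elements. We expose them in random order, starting from $S=S_0$. An element $x$ is \emph{accepted} if $h(S_{x,i(x)})\ge\lambda h(S)$, and in that case we replace $S$ by $S_{x,i(x)}$. Throughout we have $h(S)\ge e^{-\gamma m}$. By Fact~\ref{fact:cheap}, each element is rejected with conditional probability at most $2z$. So a.a.s.\ at most $5zsm$ elements are rejected.

The expected number of $s$-marked elements of $X$ that are adjacent to another one is $O(s^2m)$. For small $s$ there are at most $zsm$ of them with probability at least $1-\zeta/2$. We delete these elements, the rejected ones and $X'\sm Y$. Every colouring in the final set $S$ extends to all remaining marked elements at once, and respects their marks. \qed

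\section{Proofs of Lemmas~\ref{lem:expensive} and~\ref{lem:round}}\label{sec:round}

\begin{proof}[Proof of Lemma~\ref{lem:expensive}]
Let $|K|=\kappa n>0$ and define $w_1$ by $C_0(w_1^2+w_1p^{1/3})=\kappa/2$. We have to show that $w_1=O(w)$, so we may assume $w_1>2w_0$ and $g(Y)>0$.

Call an element of $Y$ \emph{heavy} if it lies in more than $\Delta=2kD\kappa n/(w_1m)$ of the stars of vertices from $K$. There are at most $w_1m/2$ heavy elements. We apply (T1) to the set of elements of these stars that are heavy or blocked. It shows that at least half of the vertices $x\in K$ have a transversal $A_x$ without heavy elements. Among them we find $N\ge\kappa n/(4D)$ vertices for which $A_x$ has the same size $d\ge1$ and satisfies~\eqref{eq:expensive} with the same $i$.

Let $T$ count those of these $N$ vertices for which all of $A_x$ receives the mark $i$, and let $\nu=\EE T=N\rho^d$. By~\eqref{eq:expensive} and Markov's inequality, the probability that $Y^*$ is $s$-feasible and $T>\nu/2$ is at most $g(Y)/2$. Janson's inequality~\cite[Theorem~2.14]{JLR} therefore gives
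\[
\frac{g(Y)}2\le\PP(T\le\nu/2)\le\exp\Big(-\frac{\nu^2}{8\overline\Delta}\Big).
\]
Here, by (T2),
\[
\overline\Delta=\sum_{A_x\cap A_{x'}\ne\varnothing}\rho^{|A_x\cup A_{x'}|}\le\nu\big(D\Delta\rho^{d-1}+D^2\log^4n\big).
\]
Consequently
\[
16\,(1+L(Y))\ge\min\Big\{\frac{\rho N}{D\Delta},\frac{\rho^dN}{D^2\log^4n}\Big\}.
\]
The first term is at least $\rho w_1m/(8kD^3)$. So is the second, because $\kappa n\ge w_1mp^{-2/3}$ and $\rho^{d}\ge\rho^{d_0}=n^{-o(1)}$. Hence $w_1=O(w)$.
\end{proof}

For the next proof we record a first moment bound. Adding an element multiplies the probability of an outcome of $V_p$ by $p/(1-p)\le2p$. So for every family $\cF$ of pairs of disjoint labelled sets,
\begin{equation}\label{eq:first}
\PP\big((X\sm B,B)\in\cF\text{ for some }B\subseteq X\big)\le\EE\sum_{B\subseteq V\sm X}(2p)^{|B|}\,\mathbf 1[(X,B)\in\cF],
\end{equation}
where on the right $B$ carries independent uniform labels. The expected total weight $(2p)^{|B|}$ of the sets $B$ with at most $b\le\beta m$ elements with $t\le\beta$ and at most $b_0$ other elements is at most $e^{E(b)}$, where
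\[
E(b)=b\log(2e\beta m/b)+o(m).
\]
The term $o(m)$ is absent for $\beta=1$.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We treat all parts together, with $\beta=s_0$ in (a) and $\beta=1$ in (b) and (c). Implicit constants depend on $\zeta$, but not on $\delta$ or $s_0$. Suppose that $\cG$ and $\cD(s,\beta,\delta)$ hold.

\emph{Step 1: passing to fresh marks.}
Given the elements of $X$ and the labels of the $s'$-marked ones, the remaining labels are distributed like fresh labels. So for every $\gamma>0$ the probability that $X$ is $s$-feasible and $g(X)<\gamma$ is at most $\gamma$. By~\eqref{eq:first}, outside an event of probability $1/m$, every deleted set $B$ that witnesses $\cD(s,\beta,\delta)$ satisfies
\[
L(X\sm B)\le E(\delta\beta m)+\log m\le\delta^{1-\eta}\beta m.
\]
Fix such a $B$. In case (a) we put $Y=X\sm B$ and go to Step 3.

\emph{Step 2: moving the holes to good vertices.}
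Let $\Gamma$ be the union of the clusters that meet $B$. All vertices of $\partial=N_1(\Gamma)\sm\Gamma$ are good. By Lemma~\ref{lem:typical}(4) and H\"older's inequality,
\[
|N_2(\Gamma)|=O(\delta^{1-1/q}m)\le\delta^{1-\eta}m.
\]
Let $Y$ be the union of $Y_1=X\sm(B\cup N_1(\Gamma))$ and the $s'$-feasible clusters in $\Gamma$.

We claim that $g(Y)\ge2^{-|N_2(\Gamma)|}g(X\sm B)$. Indeed, with at least this probability $(X\sm B)^*$ is $s$-feasible and no vertex of $N_2(\Gamma)$ receives a mark. Suppose this happens. Every edge of $H[Y]$ lies in $Y_1$ or in one of the retained clusters, and these clusters are $s$-feasible. An edge of $H[X\sm B]$ that meets $Y_1$ without being contained in it has a vertex in $\partial$. Its vertices are then not $s'$-marked, and they lie in $N_2(\Gamma)$, so it contains no marked vertex. Thus marked vertices that are non-adjacent in $Y_1$ are also non-adjacent in $X\sm B$, and $Y_1^*$ is $s$-feasible. This proves the claim. By Lemma~\ref{lem:typical}(5), all but $m^{\eta/2}$ elements of $X\sm Y$ are good, and in case (c) all of them are.

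\emph{Step 3: filling holes.}
In all cases we now have a set $Y$ with $L(Y)\le2\delta^{1-\eta}\beta m$ and at most $2\delta^{1-\eta}\beta m$ holes with $t\le\beta$. Put $D=\delta^{-\eta}$. A hole $x$ is \emph{regular} if $t(x)\le\beta$, if $x$ lies in no knot, if $|N_2(x)|\le D$ and, in cases (b) and (c), if $x$ is good. As long as some regular hole is not expensive for the current set $Y$, we add it to $Y$. By Observation~\ref{obs:insert} the final set satisfies
\begin{equation}\label{eq:final}
L(Y)\le8\delta^{1-2\eta}\beta m.
\end{equation}
In particular it is $s'$-feasible. Since $D^{-q}=\delta^{10}$, Lemma~\ref{lem:typical} shows that the number of irregular holes with $t\le\beta$ is at most
\[
b_1=C\delta^{10}\beta m+\begin{cases}o(m)&\text{in case (a)},\\ m^{\eta/2}&\text{in case (b)}.\end{cases}
\]
In case (c) there are no irregular holes, as $C\delta^{10}m<1$.

\emph{Step 4: counting the remaining holes.}
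For an arbitrary labelled set $Y$ we define $K(Y)\subseteq V$ as follows. It is empty unless $Y$ is tame, satisfies~\eqref{eq:final} and, in case (a), has at most $Cs_0m$ blocked elements. Otherwise it consists of the expensive vertices whose stars have at most $\min\{D,d_0\}$ edges and, in cases (b) and (c), contain no blocked element. Note that $K(Y)$ depends on $Y$ alone. For the set $Y$ from Step 3, Lemma~\ref{lem:typical}(1)--(3) show that all remaining regular holes lie in $K(Y)$.

Lemma~\ref{lem:expensive} applies with $w\le w_0+9\delta^{1-5\eta}\beta/\rho$, where $w_0=Cs_0$ in case (a) and $w_0=0$ otherwise. In cases (b) and (c) we have $p^{1/3}/\rho\le m^{-1/(3k)}\le\delta^{1/(3k)}$. Hence $|K(Y)|\le\kappa n$ for all $Y$, where
\[
\kappa=\begin{cases}
O(\delta^{1.7}+s_0^2)&\text{in case (a)},\\
O(\delta^{1.2-10\eta}+\delta^{1-5\eta+1/(3k)})\le\delta^{1+1/(4k)}&\text{in cases (b) and (c)}.
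\end{cases}
\]
By~\eqref{eq:first}, the probability that at least $b$ regular holes remain is at most
\[
e^{E(b_1)}\sum_{j\ge b}\frac{(2\kappa\beta m)^j}{j!}\le\exp\big(E(b_1)+2e\kappa\beta m-b\big).
\]
So outside a further event of probability $1/m$, the number of holes with $t\le\beta$ is at most
\[
b_1+E(b_1)+2e\kappa\beta m+\log m.
\]
This is $O(\delta^{1.7}+s_0^2)\beta m$ in case (a) and $O(\delta^{1+1/(4k)}m+m^{\eta/2}\log m)$ in case (b). Both parts follow, since $\delta_0$ and $s_0$ are small. In case (c) we have $\kappa m=o(1)$, and by~\eqref{eq:first} the probability that any hole remains is at most $e^{2\kappa m}-1=o(1)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:typical}}\label{sec:typical}

\subsection*{Tameness}
We write $\tO$ for bounds up to powers of $\log n$. Consider a family of sets of the same bounded size in which every vertex lies in at most $\Delta$ members. It splits into $O(\Delta)$ subfamilies of pairwise disjoint sets. By Chernoff's bound, with probability $1-O(\Delta n^{-4})$, the number of members of each subfamily that appear in a binomial random set is at most a constant times its expectation plus $O(\log n)$.

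For (T2) fix two vertices $u$ and $u'$. They lie in a common edge of at most $k\log n$ stars. Every other clean star containing both gives edges $e\ni u$ and $e'\ni u'$ that meet only in its centre $x$. The $2k-4$ vertices of $(e\cup e')\sm\{x,u,u'\}$ must lie in $X$. Each vertex occurs in $O(\log^2n)$ of these sets, and $np^{2k-4}=O(1)$. So a.a.s., for all pairs, $O(\log^3n)$ of them lie in $X$.

For (T1) let $X_1,\dots,X_{k-1}$ be independent copies of $V_p$. For $2\le j<k$ let $M_j$ be the matrix whose $(u,u')$ entry counts the ordered edges $(x_1,\dots,x_k)$ with $x_1=u$, $x_2=u'$ and $x_i\in X_i$ for $3\le i\le j$. Its entries are $\tO(1)$. By the splitting argument, a.a.s.\ its row and column sums are $\tO(np^{j-2})$, and every column sum of $M_{k-1}$ over the rows in $X_1$ is $\tO(np^{k-2})=\tO(1/p)$.

For $j\ge3$ write $M_j=\sum_{v\in X_j}M^v$, where $M^v$ is the part of $M_{j-1}$ with $x_j=v$. The row and column sums of $M^v$ are $\tO(1)$. So~\eqref{eq:bernstein} applies with $R=\tO(1)$ and $S^2=\tO(np^{j-2})$, and gives
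\[
\|M_j-pM_{j-1}\|=\tO\big(\sqrt{np^{j-2}}\big).
\]
Since $H$ is almost linear, $\|M_2-\overline M\|=\tO(\sqrt n)$ for some $\overline M$ with bounded entries. Hence the matrix $J=M_{k-1}-p^{k-3}\overline M$ has norm $\tO(\sqrt{np^{k-3}})=\tO(1/p)$.

Let $J_v$ be the column of $J$ with index $v$, restricted to the rows in $X_1$. Then a.a.s.\ $\|J_v\|^2=\tO(1/p)$ for all $v$. Another application of~\eqref{eq:bernstein}, with $R,S=\tO(1/p)$, yields
\[
\Big\|\sum_{v\in X_2}J_vJ_v^T\Big\|\le p\|J\|^2+\tO(1/p)=\tO(1/p).
\]
So the $X_1\times X_2$ submatrix of $J$ has norm $\tO(p^{-1/2})$. It follows that a.a.s., for all $W_1\subseteq X_1$ and $W_2\subseteq X_2$ of size at most $wm$,
\begin{equation}\label{eq:partite}
\mathbf 1_{W_1}^TM_{k-1}\mathbf 1_{W_2}=O(p^{k-3}w^2m^2)+\tO(p^{-1/2})\,wm=O(w^2+wp^{1/3})\,n.
\end{equation}

Now distribute the elements of $X$ at random among $k-1$ classes. These classes can be coupled so as to be subsets of $X_1,\dots,X_{k-1}$. Suppose that $W\subseteq X$ violates (T1). Each of the sets $e\sm\{x\}$ in (T1) meets all classes with probability at least $k^{-k}$. So with probability at least $k^{-k}/2$, a proportion of at least $k^{-k}/2$ of them do. For large $C_0$ this contradicts~\eqref{eq:partite}. Hence (T1) holds a.a.s.\ for $X$ and thus for all its subsets. This proves~(1).

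\subsection*{Explorations}
An \emph{exploration} from $v$ starts with the set $\{v\}$. In each step it adds the vertices of an edge of $H[X]$ that meets the current set. Edges that add no vertex are skipped. A step is \emph{free} if the edge meets the current set in exactly one vertex, and vertices added in other steps are called \emph{extra}.

\begin{fact}\label{fact:explore}
Given $v\in X$, the expected number of sets produced by explorations from $v$ with at most $\ell$ steps, at most $k-1$ of them not free, and with at least $j$ extra vertices is at most $e^{O(\ell)}(p\log n)^j$.
\end{fact}

\begin{proof}
A step that is not free and adds $i$ vertices contributes a factor of at most $(k\ell)^2\Delta_2p^i\le(k\ell)^2(p\log n)^i$. The free steps form at most $k$ runs. In each run the edges form a forest rooted in the current set. Its shape is given by the numbers of edges attached to the vertices in breadth-first order, so there are $e^{O(\ell)}$ shapes. Given the shape, each edge contributes a factor of at most $\Delta_1p^{k-1}=O(1)$.
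\end{proof}

Let $\ell_0=\lfloor\gamma\log n\rfloor$, with $\gamma>0$ so small that the factor $e^{O(\ell_0)}$ in Fact~\ref{fact:explore} is at most $m^{\eta/5}$. Since $mp^{k-2}=O(1)$, Markov's inequality shows that a.a.s.
\begin{enumerate}
\item[(E1)] no exploration with at most $\ell_0$ steps has $k-1$ or more extra vertices;
\item[(E2)] at most $m^{\eta/4}$ vertices start an exploration with at most $\ell_0$ steps and $k-2$ extra vertices.
\end{enumerate}
From now on all probabilities and expectations are restricted to this event. Any $2q$ vertices of $N_\ell(v)$ are reached by an exploration with at most $2q\ell$ steps. Therefore
\begin{equation}\label{eq:ball}
\EE\big(|N_\ell(v)|^{2q}\bigm|v\in X\big)\le e^{O(\ell)}\qquad\text{for }1\le\ell\le\ell_0/(2q).
\end{equation}
As the labels are independent of $V_p$, Markov's inequality gives (3) with probability at least $1-\zeta/3$, for a constant $C$ that does not depend on $s_0$.

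Every vertex of a knot starts an exploration with at most three steps and an extra vertex. So the expected number of such vertices is $O(mp\log n)$. The expected number of vertices lying in $d$ edges that are otherwise disjoint is at most $me^{O(d)}/d!$, which is $o(1)$ for $d=\lceil d_0\rceil$. This proves~(2).

\subsection*{Clusters are small}
Let $\ell_1=\lfloor\ell_0/(4q)\rfloor$. A \emph{loose path} is a sequence of edges in which consecutive edges share one vertex, called a \emph{joint}, and all other pairs are disjoint.

\begin{fact}\label{fact:sparse}
Assume \textup{(E1)} and let $v\in X$. Then fewer than $k^2$ pairwise disjoint knots meet $N_{\ell_1}(v)$. Moreover, $N_2(v)$ contains at most $12k+2$ joints of any loose path with at most $\ell_1+1$ edges.
\end{fact}

\begin{proof}
Given $k^2$ such knots, we explore from $v$ in $k-1$ stages, each of which yields an extra vertex. In each stage we follow a path of length at most $\ell_1$ from $v$ towards a knot not met so far, and we stop after the first edge $f$ that meets such a knot $Q$. The edge $f$ meets fewer than $k$ new knots, and $T=f\cap V(Q)$ has at most $k-1$ elements.

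If some edge of $Q$ contains two vertices of $T$, we add it. Otherwise we add an edge $e$ of $Q$ that meets $T$, and then the other edges of $Q$, beginning with one that meets $T\sm e$ if there is one. This gives an extra vertex, unless $Q$ consists of $e$ and an edge $e'\subseteq e\cup T$. In that case $|e'\sm e|=1$ and $|T|=2$, and the exploration $e,e',f$ has $k-1$ extra vertices. Either way we contradict (E1).

If $N_2(v)$ contains more than $12k+2$ joints, choose three of them that are separated by two gaps of more than $6k$ edges. Explore from $v$ at most six edges that reach these joints. Each gap has an edge whose $k-2$ vertices other than joints are still unexplored. We add all other edges of the two gaps and then these two edges. This gives $2(k-2)\ge k-1$ extra vertices, contradicting (E1).
\end{proof}

Clusters only grow with $s'$, so for (4) we may take $s'=s_0$. A \emph{bad sequence} is either the vertex sequence of a shortest path inside a cluster, or the sequence of joints of a loose path inside a cluster. Consider one with $\ell\le\ell_1$ terms.

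We claim that only $O(1)$ terms lie within distance two of any given marked vertex, and only $O(1)$ terms lie in knots. By Fact~\ref{fact:sparse} there are fewer than $k^2$ knots such that every knot containing a term meets one of them. For joints both claims now follow from the second part of that fact. For shortest paths they follow because knots, and balls of radius two around marked vertices, are connected sets of bad vertices of bounded diameter.

Choose a marked vertex within distance two of every term that lies in no knot. If $\ell$ exceeds a suitable constant, this gives $\Omega(\ell)$ distinct marked vertices, all of them reached by an exploration from the first term with at most $3\ell$ steps. By Fact~\ref{fact:explore}, a given $v\in X$ starts a bad sequence with $\ell$ terms with probability at most $e^{O(\ell)}s_0^{\Omega(\ell)}$. For small $s_0$ it follows that a.a.s.\ there is no bad sequence with $\ell_1$ terms, and we restrict to this event as well.

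If the longest shortest path from $v$ inside $\Gamma_v$ has $\ell$ terms, then $N_2(\Gamma_v)\subseteq N_{\ell+1}(v)$. We sum over $\ell$, using~\eqref{eq:ball} and the Cauchy--Schwarz inequality. For small $s_0$ this shows that the sum in (4) has expectation $O(m)$, with a constant independent of $s_0$. So (4) holds with probability at least $1-\zeta/3$.

\subsection*{Clusters are feasible}
Suppose that a cluster is not $s'$-feasible, and let $I$ be a set of marks that witnesses this. Precolour each $v\in I$ with $3-i(v)$. Let $O$ be a minimal set of edges in the cluster for which this precolouring has no proper extension with the colours $1$ and $2$. Then $O$ is connected. For every $e\in O$ and $v\in e\sm I$, some edge of $O$ meets $e$ exactly in $v$. To see this, colour $O-e$ properly and change the colour of $v$.

Let $e_1,\dots,e_\ell$ be a longest loose path in $O$, so that $2\le\ell\le\ell_1$. We call the vertices of $e_1\sm e_2$ and $e_\ell\sm e_{\ell-1}$ \emph{outer}. Since $|e_\ell\cap I|\le1$, the edge $e_\ell$ has an outer vertex $v\notin I$. Let $f_v\in O$ satisfy $f_v\cap e_\ell=\{v\}$. By maximality $f_v$ meets $e_1\cup\dots\cup e_{\ell-1}$. It does so in only one vertex $y_v$, for otherwise the exploration $e_1,\dots,e_{\ell-1},f_v,e_\ell$ contradicts (E1). Thus $f_v=\{v,y_v\}\cup S_v$, where $S_v$ consists of $k-2$ vertices outside the path.

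The exploration $e_1,\dots,e_\ell,f_v$ has $k-2$ extra vertices. By (E2) there are at most $m^{\eta/4}$ infeasible clusters, and by (4) each has at most $(Cm)^{1/q}$ vertices. This proves the first part of~(5).

Finally let $s'=0$, so that $I$ is empty. Then $f_v$, $y_v$ and $S_v$ are defined for all outer vertices at both ends, and by (E1) all sets $S_v$ are equal to one set $S$. Let $u$ be an outer vertex of $e_1$, and let $v$, $v'$ be distinct outer vertices of $e_\ell$. The vertex $y_u$ is an outer vertex of $e_\ell$, for otherwise $e_1,\dots,e_{\ell-1},f_u,f_v$ contradicts (E1). By symmetry, $y_v$ and $y_{v'}$ are outer vertices of $e_1$. Now the exploration $e_1,f_v,f_{v'},e_\ell$ contradicts (E1) if $\ell\ge3$, and $f_v,f_{v'},e_\ell$ does so if $k\ge4$.

So $\ell=2$, $k=3$, and $W=e_1\cup e_2\cup S$ has six vertices. Each of them is an outer vertex of one of the loose paths $e_1,e_2$ and $e_2,f_v$. Hence no edge of $O$ meets $W$ in exactly one vertex, and by (E1) none meets it in exactly two. It follows that $O$ lies inside $W$. Each of the ten partitions of $W$ into two triples contains an edge, so two edges of $O$ share two vertices. Their union $U$ has four vertices, and by (E1) no edge has exactly two vertices in $U$. Splitting $W$ into two triples with two vertices of $U$ each therefore colours $O$ properly. This contradiction completes the proof of~(5) and of Lemma~\ref{lem:typical}. \qed

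\end{document}
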